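# A proof of Lecouvey's charge conjecture for symplectic Kostka–Foulkes polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Lecouvey's cyclage charge on Kashiwara–Nakashima tableaux computes the Kostka–Foulkes polynomial of type $C_n$ for every rank and every pair of dominant weights. More precisely, the cyclage algorithm defines a statistic-preserving bijection from these tableaux to rigged configurations of twisted affine type $A$.

## 1. Introduction

Let $K^{C_n}_{\lambda,\mu}(q)$ be Lusztig's $q$-weight multiplicity for $\mathfrak{sp}_{2n}$. Its value at $q=1$ counts the set $\mathrm{KN}_n(\lambda,\mu)$ of Kashiwara–Nakashima (KN) tableaux of shape $\lambda$ and weight $\mu$ [KN]. One wants a statistic on this set that plays the role of the Lascoux–Schützenberger charge.

Lecouvey [L3] constructed such a statistic $\chi_n$ in types $B$, $C$, $D$ under restrictions on $(\lambda,\mu)$. In type $C_n$ the restriction is $\mu_{n-1}\ge\lambda_2$, and the formula fails for $n=2$, $\lambda=(3,1)$, $\mu=0$. He conjectured that another statistic, the cyclage charge $\mathrm{ch}$, works in type $C_n$ without restriction ([L2]; [L3, §3.3]).

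The best previous results known to me are these.

- Dołęga, Gerber and Torres [DGT] proved the conjecture when $\lambda$ is a single row.
- Differently defined statistics were found for $\mu=0$ by Lecouvey and Lenart [LL], and for $n=2$ by Patimo and Torres [PT].
- Choi, Kim and Lee [CKL], and then Gerber, Ion, Lecouvey and Lenart [GILL], expressed all $K^{C_n}_{\lambda,\mu}(q)$ through energy functions on Kirillov–Reshetikhin crystals of a Howe-dual algebra. These formulas do not involve Lecouvey's charge.

We prove the conjecture in full.

**Theorem A.** For every $n\geq1$ and all partitions $\lambda,\mu$ with at most $n$ parts,
$$K^{C_n}_{\lambda,\mu}(q)=\sum_{T\in \mathrm{KN}_n(\lambda,\mu)}q^{\mathrm{ch}(T)}.$$

This follows from a stronger bijective statement, Theorem B in §4. The proof uses a known fermionic formula for $K^{C_n}_{\lambda,\mu}(q)$, recalled in §3. Types $B$ and $D$ are not treated.

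We construct box-ball time evolutions that commute with the cyclage algorithm. They turn a tableau into a system of non-crossing walkers, on which symplectic cyclage becomes type $A$ cyclage. The carrier description of such evolutions comes from [FOY], and their linearization from [KOSTY]. Soliton dynamics commuting with an affine crystal structure are used for other purposes in [IMS, IMSS]. That type $A$ cyclage should govern the general case was suggested in [DGT].

## 2. The charge

We use the alphabet
$$\cdots<0<1<2<\cdots\;<\;\cdots<\bar2<\bar1<\bar0<\cdots .$$
The letters $i$ and $\bar i$ have *index* $i\in\mathbb Z$. The weight of a word is given by $\mathrm{wt}_i=\#i-\#\bar i$. Lecouvey's letters $\bar j$ and $j$ are our $n+1-j$ and $\overline{n+1-j}$, and our words are the reverses of his.

A column is *admissible* if, for every $i\ge0$, it has at most $i$ letters of index $\le i$. A KN tableau of rank $n$ is a semistandard filling with indices at most $n$, with admissible columns, and satisfying the condition of [KN] on adjacent columns. This last condition is independent of $n$ and invariant under translation of all indices.

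By a *tableau* we mean any translate of a KN tableau of any rank. So a tableau is a KN tableau of rank $n$ exactly when its indices are at most $n$ and its columns are admissible. We identify a tableau with its word, reading each column upwards and taking the columns from left to right.

A *descent* of a word $x$ is a position $t$ with $x_t>x_{t+1}$. A *flip* is a replacement of two adjacent letters
$$\bar j\,i\to i\,\bar j\quad(i\ne j),\qquad\qquad \bar i\,i\to (i-1)\,\overline{i-1}.$$
Lecouvey's plactic relations without contraction are the following *moves*. Exactly one move applies to each three-letter factor with exactly one descent.

- If the three letters are all barred or all unbarred, apply the ordinary Knuth relation.
- Otherwise, apply the unique flip or inverse flip inside the factor that leaves it with exactly one descent.

Moves preserve the weight and the largest index. We use the following consequences of [L1] (see also [L3, §§1.5, 3.3]).

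**(P1)** The class of a word $x$ under moves contains a unique tableau $P(x)$.

**(P2)** For letters $y$ and tableaux $T'$ of a fixed shape, the map $(y,T')\mapsto P(yT')$ is injective.

**(P3)** In its class, a tableau is the unique word whose sequence of lengths of maximal strictly decreasing factors is lexicographically largest. This sequence is its conjugate shape.

For (P3), work in a large interval of indices. The type $C$ crystal operators preserve descents and carry the class bijectively onto the class of a highest weight tableau. That is an ordinary Knuth class, where (P3) follows from the Robinson–Schensted correspondence.

By (P3), *a map that preserves descent sets and commutes with moves sends tableaux to tableaux of the same shape and commutes with $P$.*

Put $\mathrm{rot}(x_1\cdots x_L)=x_Lx_1\cdots x_{L-1}$. For a word without $\bar i$, let $\mathrm{del}_i$ delete all letters $i$ and lower every index greater than $i$ by one.

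**Lecouvey's algorithm** [L2]. Let $T$ have $g$ columns and partition weight $\mu$, placed at the indices $1,2,\dots$. Then $\mu_1\le g$. Repeat the following, updating $g$ and $\mu$.

1. If $\mu=0$ and $g\le1$, stop.
2. If $\mu_1=g>0$, replace $T$ by $\mathrm{del}_1T$ (*reduction*).
3. Otherwise replace $T$ by $P(\mathrm{rot}\,T)$ (*cocyclage*).

The algorithm ends at a column $C(T)$ of weight zero. Such a column $C$ consists of the letters $i,\bar i$ for $i$ in a finite set $A\subset\mathbb Z$. Define
$$\mathrm{ch}(C)=2\sum_{i\in A,\ i-1\notin A}(i-1),\qquad \mathrm{ch}(T)=\mathrm{ch}(C(T))+\#\{\text{cocyclages}\}.$$

The *history* of $T$ is the sequence of shapes met by the algorithm. Once the shapes are known, each step can be undone. This is clear for reductions, and it is (P2) for cocyclages. Hence
$$T\text{ is determined by }C(T)\text{ and its history.}\tag{1}$$

**Example.** For $n=2$, $\lambda=(3,1)$, $\mu=0$, the KN tableaux are $\bar222\bar2$, $\bar212\bar1$ and $21\bar2\bar1$. The cocyclages are
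$$\bar222\bar2\to\bar21\bar12\to21\bar2\bar1\to\bar121\bar2\to\bar220\bar0\to\bar0\bar220,\qquad \bar212\bar1\to\bar1\bar212\to\bar121\bar2 .$$
The final column has charge $0$. The three charges are $5,4,3$, in agreement with $K^{C_2}_{(3,1),0}(q)=q^5+q^4+q^3$.

From now on $\ell=\ell(\mu)$ and $|\lambda|-|\mu|=2k$ with $k\in\mathbb Z_{\ge0}$. In all other cases both sides of Theorem A vanish.

## 3. Known results used

### 3.1 Type A crystals

See [NY, Sh, Sc]. We use Kashiwara's tensor convention. Let $B^{a,s}$ be the affine type $A$ crystal of rectangular tableaux with $a$ rows and $s$ columns, and let $u^{a,s}$ be its highest element. A *path* is an element of a tensor product of such crystals. The terms "highest", "lowest" and "component" refer to the classical operators.

The combinatorial $R$-matrix, written $\cong$, is the unique affine crystal isomorphism between two orderings of a tensor product. It commutes with promotion, which on a single column adds $1$ cyclically to each entry.

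The local energy $H(x,y)\ge0$ of two paths is constant on the component of $x\otimes y$ and vanishes on products of the elements $u^{a,s}$. Suppose $x\otimes y\cong y'\otimes x'$. Then $f_0$ lowers $H$ by $1$ if it acts on the right factor in both products, raises $H$ by $1$ if it acts on the left factor in both, and otherwise preserves $H$. Moreover,
$$H(w\otimes x,y)=H(x,y)+H(w,y').\tag{2}$$
Both $R$ and $H$ are computed by Schensted insertion. They are therefore unaffected by unused letters and by order-preserving renaming of letters. For a path $b=b_1\otimes b_2\otimes\cdots$, put
$$H_j(b)=H(b_1\otimes\cdots\otimes b_{j-1},\,b_j),\qquad D(b)=\sum_jH_j(b).$$

### 3.2 Rigged configurations

For partitions $\nu,\eta$, write $Q_s(\eta)=\sum_j\min(s,\eta_j)$ and $Q(\nu,\eta)=\sum_iQ_{\nu_i}(\eta)$.

A rigged configuration for $\bigotimes_jB^{a_j,s_j}$ is a sequence of partitions $\eta^{(a)}$, one for each classical node, with nonnegative vacancy numbers
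$$P^{(a)}_s=\sum_{j:\,a_j=a}\min(s,s_j)+Q_s(\eta^{(a-1)})-2Q_s(\eta^{(a)})+Q_s(\eta^{(a+1)}).$$
Partitions at nonexistent nodes are empty. Each part $s$ of $\eta^{(a)}$ carries an integer *rigging* $r\in[0,P^{(a)}_s]$. The pairs $(s,r)$ form a multiset and are called *strings*. The *corigging* of a string is $P_s^{(a)}-r$. Put
$$cc(\eta)=\sum_{a\ge1}\bigl(Q(\eta^{(a)},\eta^{(a)})-Q(\eta^{(a)},\eta^{(a+1)})\bigr).$$

The bijection of [KSS] (see also [Sc]) sends highest paths of weight $\sum_js_j\omega_{a_j}-\sum_a|\eta^{(a)}|\alpha_a$ to rigged configurations. It has these properties.

**(R1)** It is invariant under $R$.

**(R2)** The path $b\otimes u^{a,s}$ has the same strings as $b$. The strings of $u^{a,s}\otimes b$ are those of $b$, with each string $(j,r)$ at node $a$ replaced by $(j,r+\min(s,j))$.

**(R3)** $D(b)=cc(\eta)+\sum\text{coriggings}$.

The second half of (R2) is the observation of [KOSTY, §2]. It holds for arbitrary factors because riggings and vacancy numbers rise equally, so the recursive algorithm for the bijection selects the same strings.

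### 3.3 The fermionic formula

Fix $G>|\lambda|+2$. By [GILL], $K^{C_n}_{\lambda,\mu}(q)$ is the one-dimensional sum of type $A^{(2)}_{2G-1}$ for $\bigotimes_{i=1}^nB^{G-\mu_i,1}$ and the weight $(n-\lambda'_G,\dots,n-\lambda'_1)$. By the $X=M$ theorem [OSS], this sum equals the fermionic formula of [HKOTT]. Both are normalized to be $1$ when $\lambda=\mu$. Numbering the classical nodes from the long root, we obtain
$$K^{C_n}_{\lambda,\mu}(q)=\sum q^{\,2Q(\nu,\nu)-2Q(\nu,\eta^{(1)})+cc(\eta)+2\sum(\text{riggings of }\nu)+\sum(\text{riggings of }\eta)}.\tag{3}$$
The sum is over rigged partitions $\nu,\eta^{(1)},\dots,\eta^{(G-1)}$ with $|\nu|=k$ and $|\eta^{(a)}|=\sum_{i>a}(\lambda'_i-\mu'_i)$. The vacancy numbers of $\nu$ are
$$n-\ell-2Q_s(\nu)+Q_s(\eta^{(1)}).$$
Those of $\eta$ are exactly the type $A$ vacancy numbers for $\bigotimes_j(B^{1,\nu_j})^{\otimes2}\otimes\bigotimes_{i\le\ell}B^{\mu_i,1}$.

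## 4. Model tableaux and the bijection

Let $\mathbf s=(s_1,\dots,s_m)$ be a composition of $k$. A *model word* of type $\mathbf s$ is a word in the alphabet
$$d_1<\dots<d_m<c_1<\dots<c_\ell<\bar d_m<\dots<\bar d_1$$
in which $d_j$ and $\bar d_j$ each occur $s_j$ times and $c_i$ occurs $\mu_i$ times. Standardize it by numbering equal letters $c_i$ from left to right, and all other equal letters from right to left. Descents, Knuth moves, *model tableaux* and $P$ are defined through this standardization. A Knuth move never exchanges equal letters.

Suppose a model word is factored into words $X_1\cdots X_g$ that are decreasing after standardization. For each letter, record the numbers of the factors containing it, with multiplicity. This gives a path in
$$B^{1,s_1}\otimes\cdots\otimes B^{1,s_m}\otimes B^{\mu_1,1}\otimes\cdots\otimes B^{\mu_\ell,1}\otimes B^{1,s_m}\otimes\cdots\otimes B^{1,s_1}.$$
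By the usual Robinson–Schensted duality, classical crystal operators preserve the Knuth class of the word, and the highest paths of weight $\lambda'$ are the model tableaux of shape $\lambda$.

We identify a model tableau $S$ with its path. Put $E_s(S)=Q_s(\eta^{(1)})$, where $\eta$ is its configuration. Both $D$ and $E_s$ are invariant under $R$.

Run Lecouvey's algorithm on model tableaux, with reduction deleting $c_1$ and renaming each $c_{i+1}$ as $c_i$.

**Lemma 1.** Let $S$ be a model tableau of type $\mathbf s$.

(a) The algorithm stops after exactly $D(S)$ cocyclages.

(b) $S$ is determined by $\mathbf s$ and its history. The $R$-matrix that reorders $\mathbf s$ preserves the history.

(c) The rotated letter is never $d_1$, and it is $\bar d_1$ exactly $E_{s_1}(S)$ times.

*Proof.* Consider a cocyclage step, so $g>\max(1,\mu_1)$. View the path $b$ over the alphabet $\{0,1,\dots,g\}$. Since $0$ does not occur, $f_0$ changes one entry $g$ to $0$ in the leftmost factor $b_i$ containing $g$. On words this is $\mathrm{rot}$. So cocyclage is $f_0$ followed by classical raising operators.

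For $j<i$, the number $H_j$ is unchanged. For $j\ge i$, move $b_j$ to the front of $b_1\otimes\cdots\otimes b_j$ by $R$. It becomes the first factor of a highest path over $\{1,\dots,g\}$. Its entries are therefore less than $g$, and $f_0$ does not act on it. Hence $H_i$ drops by one and the other $H_j$ are unchanged.

A reduction removes the one-element crystal $B^{g,1}$ over $\{1,\dots,g\}$. This factor passes through the others without changing them and with zero energy. So a reduction preserves the remaining $H_j$. For a single column all $H_j$ vanish. Thus the $j$-th letter of the alphabet is rotated exactly $H_j(S)$ times, which proves (a).

The final column is determined by $\mathbf s$, and steps can be undone as in (1). Also, $R$ commutes with the crystal operators and with removal of $B^{g,1}$. This proves (b).

The letter $d_1$ occurs only in the first column, so it is never rotated. Write $S=b'\otimes w$ with $w\in B^{1,s_1}$, and let $u=u^{1,s_1}$. By (R2) and (R3),
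$$E_{s_1}(S)=D(S\otimes u)-D(S)=H(b'\otimes w,u).$$
Now $R$ fixes $w\otimes u$, which lies in the component of $u\otimes u$. By (2), the right side equals $H(b',w)$. This is the number of rotations of $\bar d_1$. ∎

A column $C$ of weight zero, with set $A$, defines an $\mathfrak{sl}_2$ path on a large interval $[\alpha,\beta]$: put $2$ at the sites in $A$ and $1$ elsewhere. Take the strings of this highest path and add $\alpha-1$ to each rigging. We call the resulting pairs $(\nu_j,r_j^\circ)$ the *strings of $C$*.

By (R2), they do not depend on the interval. Every multiset of pairs in $\mathbb Z_{>0}\times\mathbb Z$ arises from a unique column, since it is a rigged configuration for any large enough interval.

Let $\mathcal R$ be the set of triples $(\nu,r,S)$ where:

- $\nu$ is a partition of $k$;
- $S$ is a model tableau of type $\nu$ and shape $\lambda$;
- the $r_j$ are integer riggings of $\nu$, unordered among equal parts, with
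$$0\le r_j\le n-\ell-2Q_{\nu_j}(\nu)+E_{\nu_j}(S).\tag{4}$$

**Theorem B.** For each $(\nu,r,S)\in\mathcal R$ there is a unique tableau $T$ of weight $\mu$ that has the same history as $S$ and whose final column has the strings $(\nu_j,\ r_j-E_{\nu_j}(S))$. This defines a bijection $\mathcal R\to\mathrm{KN}_n(\lambda,\mu)$, and
$$\mathrm{ch}(T)=D(S)+2Q(\nu,\nu)+2\sum_j\bigl(r_j-E_{\nu_j}(S)\bigr).\tag{5}$$

If $k=0$, there are no barred letters and $T=S$. Both theorems then follow from Lemma 1, (R3) and (3). We assume $k\ge1$ from now on.

## 5. Symmetries of the algorithm

### 5.1 Words as paths

Let $x=x_1\cdots x_L$ be a word, and let $\Delta=\Delta(x)$ be the set of positions of its barred letters. Put
$$\pi_i=\{t:x_t=i\}\cup\{t\in\Delta:x_t\ne\bar i\},$$
viewed as a column over $\{1,\dots,L\}$. Its size is $|\Delta|+\mathrm{wt}_i(x)$. It equals $\Delta$ exactly when the index $i$ does not occur in $x$. For an interval $I=[\alpha,\beta]$ containing all indices of $x$, put
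$$\pi_I(x)=\pi_\alpha\otimes\cdots\otimes\pi_\beta .$$
Any path of $|I|$ columns with the same content comes from a unique word with the same $\Delta$.

We call a tensor factor *inert for $t$* if $\varepsilon_t=\varphi_t=0$ on it.

**Lemma 2.**

(a) $\mathrm{rot}$ corresponds to promotion.

(b) Let $x_t$ be barred and $x_{t+1}$ unbarred. If their flip keeps all indices in $I$, then $\varepsilon_t(\pi_I(x))=0$ and the flip corresponds to the simple reflection $f_t^{\max}$. Otherwise $\varepsilon_t=1$.

(c) If $x_t,x_{t+1}$ are both barred or both unbarred, then $\varepsilon_t$ is $1$ when $t$ is a descent and $0$ when it is not.

(d) Suppose $x_t,x_{t+1},x_{t+2}$ are all barred or all unbarred, with exactly one descent. Then the $\{t,t+1\}$-component of $\pi_I(x)$ is the adjoint $\mathfrak{sl}_3$ crystal, and the Knuth move exchanges its two elements of weight zero.

*Proof.* Part (a) is clear. Give a factor the sign $+$ if it contains $t$ but not $t+1$, and the sign $-$ in the opposite case. In the signature rule, pairs $+-$ cancel.

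For (b), let $x_tx_{t+1}=\bar j\,i$. If $i\ne j$, the factors $i$ and $j$ have no sign and all others have sign $+$. If $i=j$, factor $i$ has sign $-$ and all others have sign $+$. This $-$ cancels against factor $i-1$, provided $i-1\in I$. In both cases, changing all uncancelled signs $+$ gives the flipped word.

For unbarred letters, (c) is immediate from the signature rule. For (d), rename $t,t+1,t+2$ as $1,2,3$ and read these entries along the path. The two Knuth relations become $132\leftrightarrow231$ and $312\leftrightarrow213$, as required. The barred case follows by complementing each $\pi_i$ and reversing $I$, which exchanges $e_t$ and $f_t$. ∎

### 5.2 Time evolutions

Let $\mathcal W$ be the set of words with $k$ barred letters and with all $\mathrm{wt}_i\ge0$. We define two kinds of maps on $\mathcal W$, both preserving $\Delta$.

First, any rearrangement of the entries of the weight gives a map $\sigma$, obtained by applying $R$ to $\pi_I(x)$ for large $I$.

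Second, call $x$ *separated* if its barred letters come first. For separated $x$, raise $\pi_I(x)$ as far as possible by the operators $e_t$ with $t\ne k$, and call the result $\pi_I^+(x)$. The factors $\Delta=u^{k,1}$ are inert for these operators, and they have $\varphi_k=1$, $\varepsilon_k=0$. Hence $\pi^+_I(x)$ is highest when $\alpha\ll0$.

The *spectrum* of $x$ is the multiset of strings of $\pi_I^+(x)$ at node $k$, with $\alpha-1$ added to each rigging. It is independent of $I$ by (R2). By the weight formula in §3.2, the lengths of these strings sum to $k$.

Let $\gamma:\{1,\dots,k\}\to\mathbb Z$ be any function. Add $\gamma(s)$ to the rigging of every string of length $s$ at node $k$. For $\alpha\ll0\ll\beta$, all riggings and coriggings at that node are large, so the result is again a rigged configuration. Take its highest path and undo the raising operators used above. This gives the path of a separated word $\tau_\gamma x$, which is independent of $I$ by (R2).

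For each $\Delta$, flips give a bijection from separated words to words with barred positions $\Delta$. It does not depend on the order of the flips, since any two orders differ by commuting flips at disjoint positions. We use it to extend $\tau_\gamma$ and the spectrum to all of $\mathcal W$.

We have $\tau_\gamma\tau_{\gamma'}=\tau_{\gamma+\gamma'}$. By Lemma 2(b) and (R1), each $\sigma$ preserves the spectrum and commutes with $\tau_\gamma$. We call the invertible maps $\tau_\gamma\sigma$ *symmetries*.

**Proposition 3.** Symmetries preserve descent sets and commute with moves and with $\mathrm{rot}$. Hence they preserve tableaux and their shapes, and they commute with $T\mapsto P(\mathrm{rot}\,T)$.

*Proof.* Moves on mixed triples are defined by flips and descents. So for $\sigma$ the claim follows from Lemma 2.

For $\tau_\gamma$ it suffices to take $\gamma=\min(s,\cdot)$ with $1\le s\le k$, since these functions form a $\mathbb Z$-basis. Let $\Delta^s\in B^{k,s}$ be the tableau all of whose columns equal $\Delta$. We claim that, for large $I$,
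$$\Delta^s\otimes\pi_I(x)\;\cong\;\pi_I(\tau_\gamma x)\otimes\Delta^s.\tag{6}$$
For separated $x$, the corresponding relation for $\pi_I^+$ follows from (R1) and (R2), and lowering gives (6). At the position $t$ of a flip, all four displayed factors have $\varepsilon_t=0$. So $f_t^{\max}$ acts on each of them separately, and (6) persists under flips. This proves the claim.

Relation (6) determines $\tau_\gamma x$. Applying promotion to it shows that $\tau_\gamma$ commutes with $\mathrm{rot}$; here we use that $\Delta^s$ is the only element of its weight. If $t,t+1$ are both in $\Delta$ or both outside it, then $\Delta^s$ is inert for $t$. Lemma 2(c),(d) now give the remaining assertions. ∎

### 5.3 Compatibility with reduction

**Lemma 4.** Let $x\in\mathcal W$ be a product of $g$ strictly decreasing words, and let $x'=\tau_\gamma\sigma x$. If $\mathrm{wt}_i(x)=\mathrm{wt}_{i'}(x')=g$, then
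$$\mathrm{del}_{i'}x'=\tau_\gamma\sigma'(\mathrm{del}_ix),$$
where $\sigma'$ is the rearrangement between the two remaining weights.

*Proof.* Each of the $g$ factors of $x$ contains $i$, and none contains $\bar i$.

We first compute $R$ on $\pi_i\otimes\pi_{i+1}$ by the bracketing rule [NY]. Positions in $\pi_{i+1}\setminus\pi_i$ open brackets, and positions in $\pi_i\setminus\pi_{i+1}$ close them. Here every opening bracket is a letter $i+1$, and it is closed at once by the following letter $i$. So $R$ transfers all unmatched closing positions to $\pi_{i+1}$.

The effect is to interchange the indices $i$ and $i+1$ in each decreasing factor, keeping that factor sorted. Applying $\mathrm{del}_{i+1}$ to the result gives $\mathrm{del}_ix$. The same argument applies to $x'$, which has the same descents. By iterating, we may assume that $i=i'=z$ is as large as we please, without changing the two deleted words.

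Let $Z$ be the set of positions of $z$ in $x$. The factors $\pi_j$ with $j<z$ avoid $Z$, and after renaming positions they are the factors of $\mathrm{del}_zx$. Also $\pi_z=\Delta\cup Z$, and
$$\Delta^s\otimes(\Delta\cup Z)\cong(\Delta\cup Z)\otimes\Delta^s,$$
because each side is the only element of its weight.

Since $R$ ignores unused letters, inserting $z$ at the positions $Z$ commutes with rearrangements below $z$. For the same reason it preserves relation (6) once $z$ is large. Finally, $\tau_\gamma$ is a fixed finite product of the maps in (6) and their inverses, so one large $z$ suffices. ∎

### 5.4 The spectrum detects admissibility

Say that a word *lies above $h$* if every word obtained from it by flips and inverse flips has all its indices greater than $h$. This property passes to factors.

**Lemma 5.**

(a) Let $x\in\mathcal W$ have weight supported on indices greater than $h$. Then $x$ lies above $h$ if and only if every rigging in its spectrum is at least $h$.

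(b) A column lying above $0$ is admissible.

*Proof.* Let $x$ be any separated word having both barred and unbarred letters. In this proof, $k$ denotes its number of barred letters. Put $I=[h+1,\beta]$ with $\beta\gg0$. We first show:
$$x\text{ lies above }h\iff x\text{ has indices in }I\text{ and }\pi^+_I(x)\text{ is highest.}\tag{7}$$

Call a word $y$ with indices in $I$ *$I$-extreme* if $\pi_I(y)$ maximizes, within its component, the number of entries belonging to $\Delta(y)$. For separated $y$, this says that $\pi_I^+(y)$ is highest. If the barred letters of $y$ come last, it says that lowering by the $f_t$ with $t\ne L-k$ gives a lowest path.

By Lemma 2(b) and Weyl symmetry, a flip that stays in $I$ preserves extremeness in both directions. No flip of an extreme word leaves $I$, since otherwise $e_t$ would increase the count. This proves the implication from right to left in (7).

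Conversely, suppose $x$ lies above $h$. Let $y$ be obtained by flipping all barred letters to the end. For $I'=[\alpha,\beta]$ with $\alpha\ll0$, the word $x$ is $I'$-extreme, and hence so is $y$. Now $\pi_{I'}(y)$ is $\pi_I(y)$ preceded by factors that are inert for all $t\neq L-k$. The right factor of a lowest path is lowest. So $y$ is $I$-extreme, and hence so is $x$. This proves (7).

(a) We may assume that $x$ is separated. If $\pi_I^+(x)$ is highest, its riggings are nonnegative, so those of the spectrum are at least $h$.

Conversely, suppose they are at least $h$. Subtracting $h+1-\alpha$ from the riggings of $\pi^+_{I'}(x)$ at node $k$ gives a rigged configuration for $I$. By (R2), $\pi_{I'}^+(x)$ is the corresponding highest path preceded by copies of $u^{k,1}$. These copies are inert for $t\ne k$, so the right side of (7) holds.

(b) Let $A$ and $A'$ be the sets of indices of the unbarred and barred letters of the column. If either is empty, the claim is clear. Otherwise factor $i$ of $\pi_I^+$ consists of $1,\dots,k-1$, together with $k$ if $i\notin A'$, and with $k+1$ if $i\in A$.

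This path is highest exactly when every interval $[1,i]$ has at least as many elements outside $A\cup A'$ as inside $A\cap A'$. That inequality is $|A\cap[1,i]|+|A'\cap[1,i]|\le i$. ∎

### 5.5 Columns of weight zero

**Lemma 6.** Let $C\in\mathcal W$ be a column of weight zero, with set $A$ and strings $(s_j,r_j^\circ)$ for $1\le j\le m$, listed in any order. Let $\nu$ be the partition formed by the $s_j$.

(a) $\max A\le N$ if and only if $r_j^\circ\le N-2Q_{s_j}(\nu)$ for all $j$.

(b) $\mathrm{ch}(C)=2Q(\nu,\nu)+2\sum_jr_j^\circ$.

(c) $\tau_\gamma C$ is the column with strings $(s_j,r_j^\circ+\gamma(s_j))$.

(d) Put $p_j=r_j^\circ+s_j+2\sum_{i<j}\min(s_i,s_j)$. If $p_{j+1}-p_j\ge s_j+s_{j+1}$ for all $j$, then $A=\bigcup_j[p_j+1,p_j+s_j]$.

*Proof.* (a) The inequalities say that the strings form a rigged configuration for $[\alpha,N]$ with $\alpha\ll0$. Now use (R2).

(b) Evaluating (R3) on $[\alpha,\beta]$ gives
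$$\sum_{i\in A,\ i-1\notin A}(\beta-i+1)=Q(\nu,\nu)+\sum_j\bigl(\beta-2Q_{s_j}(\nu)-r_j^\circ\bigr).$$
This holds for all large $\beta$. Compare the constant terms.

(c) By Proposition 3, $\tau_\gamma C$ is a column of weight zero. Take $\gamma=\min(s,\cdot)$ and raise (6) by the $e_t$ with $t\neq k$. As in Lemma 5(b), the factors of $\pi_I^+(C)$ are $\{1,\dots,k-1,k+1\}$ on $A$ and $\{1,\dots,k\}$ elsewhere. The same description applies to $\tau_\gamma C$.

Consider rectangles whose first $k-1$ rows are those of the highest element and whose last row uses only $k$ and $k+1$. Pairs of such rectangles are characterized by their weights, so $R$ preserves them. On these pairs $R$ is the $\mathfrak{sl}_2$ $R$-matrix, because it commutes with $e_k,f_k$ and the $\mathfrak{sl}_2$ tensor product is multiplicity free. Now apply (R1) and (R2) for $\mathfrak{sl}_2$.

(d) We compute the strings of the stated union. The $\mathfrak{sl}_2$ bijection reads the path from left to right. A letter $1$ changes no string and raises all coriggings by one. A letter $2$ lengthens a longest string of corigging zero, or starts a new string if there is none, and gives that string corigging zero. It lowers the other coriggings by at most one.

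The $j$-th block of letters $2$ is preceded by at least $s_j$ letters $1$. So no earlier string is selected during this block. The block creates one string of length $s_j$, whose normalized rigging is $p_j+s_j-2\sum_{i\le j}\min(s_i,s_j)=r_j^\circ$. ∎

## 6. Non-crossing walkers

Let $v$ be a model word of type $\mathbf s$, let $p\in\mathbb Z^m$, and let $z\in\mathbb Z$. Place walker $j$ at height $p_j$. Read $v$ from left to right and write a word $\Psi(v,p)$ as follows.

- At $\bar d_j$, walker $j$ steps up from its height $i-1$ to $i$, and we write $\bar i$.
- At $d_j$, walker $j$ steps down from its height $i$ to $i-1$, and we write $i$.
- At $c_i$, we write $z+i$.

Every walker returns to its starting height. So the weight of $\Psi(v,p)$ is $\mu$, placed at $z+1,\dots,z+\ell$. Moreover,
$$\mathrm{rot}\,\Psi(v,p)=\Psi(\mathrm{rot}\,v,p').\tag{8}$$
Here $p'_j=p_j-1$ if the rotated letter is $\bar d_j$, $p'_j=p_j+1$ if it is $d_j$, and $p_j'=p_j$ otherwise.

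Let $\bar\delta_j(a)$ count the letters $\bar d_j$ among the first $a$ barred letters of $v$. Let $\delta_j(b)$ count the letters $d_j$ among its first $b$ unbarred letters. Put
$$h_j(a,b)=p_j+\bar\delta_j(a)-\delta_j(b).$$
These are the heights that occur in all shuffles of the barred and unbarred subwords. Call $(v,p)$ *ordered* if
$$h_1(a,b)\le\dots\le h_m(a,b)\le z\qquad\text{for all }a,b.$$

**Lemma 7.**

(a) For fixed $j$, the condition "$h_j\le h_{j+1}$ for all $a,b$" is invariant under Knuth moves on $v$ and under deletion of letters $c_i$. If $s_j=s_{j+1}$, it is also invariant under $(v,p)\mapsto(\mathrm{rot}\,v,p')$.

(b) On ordered pairs, $v\mapsto\Psi(v,p)$ preserves descent sets and commutes with moves.

(c) If $(v,p)$ is ordered, then $\Psi(v,p)$ lies above $p_1-s_1$.

*Proof.* (a) The condition reads
$$p_{j+1}-p_j\ge\max_a\bigl(\bar\delta_j(a)-\bar\delta_{j+1}(a)\bigr)+\max_b\bigl(\delta_{j+1}(b)-\delta_j(b)\bigr).$$
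Adding $s_j$ to the second maximum gives the greatest length of a subword of the form $d_{j+1}\cdots d_{j+1}d_j\cdots d_j$. After standardization, this is the length of a longest decreasing subword in an interval of the alphabet. It is therefore a Knuth invariant. The first maximum is treated in the same way. The letters $c_i$ play no role.

If $s_j=s_{j+1}$, both differences are periodic when $v$ is repeated cyclically. So rotation does not change the set of values of $h_{j+1}-h_j$.

(b) First, exchanging adjacent letters $\bar d_i\,d_j\to d_j\,\bar d_i$ induces a flip. For $i=j$ it induces $\bar h\,h\to(h-1)\,\overline{h-1}$ for some $h$. For $i\ne j$ it exchanges the two written letters, and their indices differ. Indeed, equal indices would make the two walkers exchange heights $h-1$ and $h$, contrary to their order. Exchanging $\bar d_i$ with a letter $c_j$ also induces a flip, because all heights are at most $z$.

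Next consider a factor of $v$ made of at most three unbarred letters. Suppose $d_i$ precedes $d_j$ in it. We claim that the first written letter exceeds the second exactly when $i\ge j$. Let $h_i,h_j$ be the heights just before this $d_i$.

- If $i=j$, the claim is clear.
- If $i>j$, the order after the step $d_i$ gives $h_i-1\ge h_j$, which proves the claim.
- If $i<j$, the second written letter is $h_j\ge h_i$, unless it is the last letter of the factor $d_id_jd_j$. In that case it is $h_j-1$, and the order after all three steps gives $h_j-2\ge h_i-1$. Again it is at least $h_i$.

Comparisons involving letters $c_i$ are clearly preserved. So the factor and its image have the same standardization. A Knuth move exchanges two distinct model letters, so it exchanges their images without changing them.

Barred factors are handled by reversing time, which exchanges $d_j$ with $\bar d_j$. Thus $\Psi$ respects descents, flips, and Knuth moves on unmixed triples. It therefore respects all moves.

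(c) By the first paragraph of the proof of (b), flips and inverse flips only reshuffle the barred and unbarred subwords. All heights stay at least $p_1-s_1$. The index written by a step is the larger of its two heights, and the remaining letters have index greater than $z$. ∎

## 7. Proof of Theorems A and B

Fix $(\nu,r,S)\in\mathcal R$. Put $r_j^\circ=r_j-E_{\nu_j}(S)$, and let $C$ be the column with strings $(\nu_j,r_j^\circ)$.

**Step 1: construction of $T$.** Relist the strings as $(s_j,r_j^\circ)$, so that equal lengths form consecutive blocks and the riggings increase weakly within each block. The blocks may be in any order. Relist the $r_j$ accordingly. Let $S'$ be the image of $S$ under $R$ that has type $\mathbf s$. It has the same history as $S$, and the same values of $D$ and $E_s$.

Choose $\gamma$ so that the numbers
$$p_j^\circ=r_j^\circ+\gamma(s_j)+s_j+2\sum_{i<j}\min(s_i,s_j)$$
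satisfy $p^\circ_{j+1}-p_j^\circ\ge2D(S)+2k$ whenever $s_j\ne s_{j+1}$. The values of $\gamma$ at lengths not occurring in $\nu$ are arbitrary. When $s_j=s_{j+1}$, we automatically have $p_{j+1}^\circ-p_j^\circ\ge2s_j$. Choose $z\ge p_m^\circ+D(S)+k$.

Let $S'=S_0,S_1,\dots,S_N$ be the run of the algorithm. It ends at
$$S_N=\bar d_1^{\,s_1}\cdots\bar d_m^{\,s_m}\,d_m^{\,s_m}\cdots d_1^{\,s_1}.$$
Define height vectors $p^{(0)},\dots,p^{(N)}$ backwards from $p^{(N)}=p^\circ$, so that they obey (8) at cocyclages and are unchanged at reductions.

All the pairs $(S_i,p^{(i)})$ are ordered. Indeed, all heights of walker $j$ stay within $D(S)+k$ of $p_j^\circ$. This gives the bound by $z$ and the inequalities between different blocks. Within a block, the inequalities hold for $i=N$, and hence for all $i$ by Lemma 7(a).

By Lemma 7(b) and (P3), $F_i=\Psi(S_i,p^{(i)})$ is a tableau of the same shape as $S_i$. At a cocyclage we have $F_{i+1}=P(\mathrm{rot}\,F_i)$, and at a reduction $F_{i+1}=\mathrm{del}_{z+1}F_i$. By Lemma 6(c),(d), $F_N=\tau_\gamma C$.

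Let $\theta=\tau_\gamma\sigma$, where $\sigma$ moves a partition weight from the indices $1,2,\dots$ to $z+1,z+2,\dots$. By Proposition 3 and Lemma 4, the tableaux $\theta^{-1}F_i$ are related by the corresponding cocyclages and reductions $\mathrm{del}_1$. The choice of step depends only on the shape and the remaining weight. So these tableaux form the run of Lecouvey's algorithm on
$$T=\theta^{-1}F_0 .$$
Thus $T$ has weight $\mu$, the history of $S$, and final column $C$. By (1), **$T$ does not depend on the order of the blocks, on $\gamma$, or on $z$.** Formula (5) follows from Lemmas 1(a) and 6(b).

**Step 2: the indices of $T$ are at most $n$.** By the upper bound in (4) and Lemma 6(a), the indices of $C$ are at most $n-\ell$. Cocyclage preserves the largest index. Undoing one of the $\ell$ reductions raises this bound by one.

**Step 3: the columns of $T$ are admissible.** By Lemma 1(c),
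$$p_1^{(0)}-s_1=p_1^\circ+E_{s_1}(S)-s_1=r_1+\gamma(s_1)\ge\gamma(s_1).$$
So $\theta T=F_0$ lies above $\gamma(s_1)$, by Lemma 7(c). By Lemma 5(a), every string $(s,\rho)$ in the spectrum of $T$ satisfies
$$\rho+\gamma(s)\ge\gamma(s_1).\tag{9}$$
This holds for every choice allowed in Step 1.

If $s$ were not a part of $\nu$, we could take $\gamma(s)$ arbitrarily negative, contradicting (9). So $s$ is a part of $\nu$, and we may put its block first. Then (9) gives $\rho\ge0$.

By Lemma 5(a), $T$ lies above $0$. Hence so does each of its columns, and they are admissible by Lemma 5(b). Together with Step 2, this gives $T\in\mathrm{KN}_n(\lambda,\mu)$.

**Step 4: bijectivity.** From $T$ we recover $C$, and hence $\nu$ and $r^\circ$. The history then gives $S$ by Lemma 1(b), and so we recover $r$. Thus $\mathcal R\to\mathrm{KN}_n(\lambda,\mu)$ is injective.

Now take a term of (3). Let $S$ be the highest path with configuration $\eta$ whose coriggings are the given riggings of $\eta$. It is a model tableau of type $\nu$ and shape $\lambda$, and the riggings of $\nu$ satisfy (4). This embeds the terms of (3) in $\mathcal R$. By (R3) and the identity $\sum_jE_{\nu_j}(S)=Q(\nu,\eta^{(1)})$, the exponent of the term equals the right side of (5).

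The number of terms in (3) is $K^{C_n}_{\lambda,\mu}(1)=|\mathrm{KN}_n(\lambda,\mu)|$. Therefore both injections
$$\{\text{terms of (3)}\}\hookrightarrow\mathcal R\hookrightarrow\mathrm{KN}_n(\lambda,\mu)$$
are bijections. This proves Theorem B. Their composite carries the exponent in (3) to $\mathrm{ch}$, which proves Theorem A. ∎
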